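# Automatic regularity of isomorphisms between hyperbolic group factors, and the equivariant Berezin quantization of the ball

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $\Gamma$ and $\Lambda$ be hyperbolic groups with stably isomorphic von Neumann algebras. An isomorphism writes each element of $\Gamma$ as a Fourier series over $\Lambda$, and a priori the coefficients are only square summable. We show that a spectral gap in the first cohomology of $\Gamma$ forces them to decay, after a conjugation. For every torsion-free hyperbolic group with property (T), their squares have a finite moment of order greater than one. When the gap is large enough they decay rapidly, and for two such groups the isomorphism comes from the reduced $C^*$-algebras. Arbitrary 2-cocycles are allowed.

The question comes from Rădulescu's paper [Ra] on the equivariant Berezin quantization of the half plane. He identified the algebras of the deformation with amplifications of $\mathcal L(\Gamma)$. He then constructed smooth subalgebras carrying a cyclic cocycle, meant to measure the obstruction to their being isomorphic. This raises the problem of whether the von Neumann algebra knows its smooth structure.

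For Fuchsian groups it does not. The free group factors are all isomorphic [OA1], so Rădulescu's algebras for $PSL(2,\mathbb Z)$ are all isomorphic, and surface groups give the same factor [Sh1]. Our results give the opposite answer beyond a threshold. In particular, the quantization of a compact quotient of the ball in $\mathbb C^n$, $n\ge3$, runs through a continuum of isomorphism classes.

Property (T) alone does not allow one to recover a group from its factor (see [Zh]). For Kazhdan lattices, including those in $Sp(n,1)$, the group and the cocycle are recovered in [OA2]. That conclusion is stronger than ours, but its proof uses the ambient algebraic group, which a general hyperbolic group does not have. Also, the vanishing of the first $L^2$-Betti number is an invariant of the factor for finitely presented sofic groups [Sh2].

The finite moment that we obtain is the analogue of integrability of a measure equivalence, which is a hypothesis in [BFS]. Here it is a conclusion. We use it to recover the conformal dimension of the boundary for a class of groups that includes lattices in Fuchsian buildings.

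## 0. Definitions and outline of the proofs

Throughout, $\Gamma$ is a torsion-free non-elementary hyperbolic group with a finite symmetric generating set $S$, and $\Lambda$ is any hyperbolic group. Word lengths are written $|\cdot|$. We fix scalar 2-cocycles $\sigma$ on $\Gamma$ and $\omega$ on $\Lambda$.

Let $\mathcal N=\mathcal L(\Lambda,\omega)$, with canonical unitaries $v_h$ and trace $\tau$. Let $\mathcal M=\mathcal N\,\overline\otimes\, B(\ell^2)$, with its usual trace $\operatorname{Tr}$. An element $x\in L^2(\mathcal M)$ has an expansion $\sum_h v_h\otimes x(h)$ with Hilbert–Schmidt coefficients. Put
$$\|x\|_{H^a}^2=\sum_h(1+|h|)^{2a}\|x(h)\|_2^2,\qquad H^\infty=\bigcap_aH^a .$$

A *realization* of $(\Gamma,\sigma)$ is the image $(u_g)$ of the canonical unitaries under an isomorphism of $\mathcal L(\Gamma,\sigma)$ onto $e\mathcal Me$, where $e=u_1$ is a projection of finite trace $t$. Thus a realization is an isomorphism $\mathcal L(\Gamma,\sigma)\cong\mathcal N^t$. Its *conjugates* are the realizations $wu_gw^*$ with $w\in\mathcal M$, $w^*w=e$.

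**Definition.** Let $2\le p<\infty$ and $1/p+1/p'=1$. We say that $\Gamma$ has property $(F_p)$ if there are $c,C>0$ and, for every $k\geq 1$, a probability measure $\mu_k$ on $\Gamma$ and functions $a_k^s$ on $\Gamma\times S$ $(s\in S)$, all supported in $|g|\le Ck$, such that
$$\sum_g\mu_k(g)\big(F(sg)-F(g)\big)=\sum_{g,s'}a_k^s(g,s')\big(F(gs')-F(g)\big)\tag{0.1}$$
for every function $F$ on $\Gamma$, and
$$\|\mu_k\|_{p'}+\|a_k^s\|_{p'}\le Ce^{-ck}.$$
Let $p(\Gamma)$ be the supremum of these $p$, with $p(\Gamma)=2$ if there are none.

So $a_k^s$ is a flow of small energy from $\mu_k$ to its translate. The property is a quantitative form of the vanishing of first $\ell^p$-cohomology (compare [BP2]).

Call a group *of Poincaré type $Q$* if it acts geometrically on a proper geodesic hyperbolic space whose boundary has an Ahlfors $Q$-regular visual metric with a $(1,1)$-Poincaré inequality. Cocompact lattices in $SO(n,1)$ and $PU(n,1)$ are examples, with $Q=n-1$ $(n\ge3)$ and $Q=2n$ $(n\ge2)$ [Je]. So are cocompact lattices in Bourdon's buildings $I_{m,q}$, with $Q=1+\log(q-1)/\operatorname{arccosh}\frac{m-2}2$ [BP1].

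We check in §1 that $p(\Gamma)\ge Q$ for Poincaré type $Q$, and that $p(\Gamma)>2$ under property (T).

**Theorem A.** *Suppose $p(\Gamma)>2$. This holds if $\Gamma$ has property (T), and more generally if $H^1(\Gamma,\pi)=0$ for every unitary representation $\pi$ weakly contained in the regular one. Let $u$ be a realization of $(\Gamma,\sigma)$.*

*(i) For every $a<\frac12(p(\Gamma)-1)$, some conjugate of $u$ lies in $H^a$. In particular this holds for some $a>\frac12$.*

*(ii) If $p(\Gamma)>4$, some conjugate of $u$ lies in $H^\infty$, hence in $C_r^*(\Lambda,\omega)\otimes\mathcal K$.*

**Theorem B.** *If $p(\Gamma)>2$ and a realization exists, then the Ahlfors regular conformal dimension of $\partial\Lambda$ is at least $p(\Gamma)$. Consequently, if two torsion-free groups of Poincaré types $Q>2$ and $Q'$ have stably isomorphic twisted factors, then $Q=Q'$.*

**Theorem C.** *Suppose that $\Lambda$ is also torsion-free and that $p(\Gamma),p(\Lambda)>4$. Every realization has a conjugate which maps $C_r^*(\Gamma,\sigma)$ onto a corner of $C_r^*(\Lambda,\omega)\otimes\mathcal K$.*

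*In particular, $\mathcal L(\Gamma)\cong\mathcal L(\Lambda)^t$ implies that $t=1$, that $K_*(B\Gamma)\cong K_*(B\Lambda)$, and that the two groups have the same Euler characteristic.*

Let $\pi_r$, $r>n$, be the projective representation of $PU(n,1)$ on the Bergman space of the ball with weight $(1-|z|^2)^{r-n-1}$. For a lattice $\Gamma$, the algebras of the equivariant Berezin quantization are the commutants $\mathcal A_r=\pi_r(\Gamma)'$ ([Be], [Ra]).

**Corollary D.** *Let $\Gamma\subset PU(n,1)$, $n\ge3$, be a torsion-free cocompact lattice. Each stable isomorphism class occurs among the $\mathcal A_r$ for at most countably many $r$.*

For $2<p(\Gamma)\le4$ we obtain only the Sobolev regularity (i), and we do not know whether (ii) holds.

The proof of Theorem A is an iteration, in the spirit of Weil's local rigidity [We] and of Nash–Moser smoothing. If a realization is $\varepsilon$-close to words of length $R$, its high frequency part should be nearly a 1-cocycle, and therefore removable by a conjugation.

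The difficulty is that closeness holds only in $L^2$. The error may have size one on a projection of trace $\varepsilon^2$, and then the quadratic terms are as large as the linear ones. Moreover, $\Lambda$ may have property (T), so there is no completely positive smoothing.

We dominate the commutators with the frequency cutoff by positive elements of the algebra (§2). Averaging these over $\Gamma$ gives a conjugate realization that nearly commutes with the cutoff. For that realization the high frequency part does satisfy a cocycle identity, which we solve (§3). The iteration is carried out in §4, and the applications follow in §§5 and 6.

Below, $C$ and $c$ denote positive constants that may change from line to line.

## 1. Flows and averages on $\Gamma$

**Lemma 1.1.** *If $H^1(\Gamma,\pi)=0$ for all $\pi$ weakly contained in the regular representation, then $p(\Gamma)>2$.*

*Proof.* On the Cayley complex of a finite presentation consider the Laplacians $\Delta_0=\partial_1\partial_1^*$ and $\Delta_1=\partial_1^*\partial_1+\partial_2\partial_2^*$. They are matrices over $\mathbb R\Gamma$, and $\partial_1\Delta_1=\Delta_0\partial_1$.

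The first is invertible over $C_r^*(\Gamma)$ by nonamenability. So is the second. Otherwise a state vanishing on $\Delta_1$ would give a representation of $C_r^*(\Gamma)$ with a nonzero cocycle orthogonal to all coboundaries.

For a large constant $b$ put $\mu_k=(1-\Delta_0/b)^k\delta_1$ and $a_k^s=(1-\Delta_1/b)^k[1,s]$, where $[1,s]$ is the edge from $1$ to $s$. Then (0.1) holds. The $\ell^2$ norms decay exponentially and the $\ell^1$ norms grow at most exponentially. Hölder's inequality gives $(F_p)$ for some $p>2$. ∎

**Lemma 1.2.** *If $\Gamma$ is of Poincaré type $Q$, it has $(F_p)$ for $2\le p<Q$.*

*Proof.* Scale the space so that the visual metric is comparable to $e^{-(\xi|\eta)}$, and let $\nu$ be the regular probability measure on the boundary.

Take a maximal $e^{-k}$-separated set $(\xi_j)$, and an associated partition of unity $(\psi_j)$ with Lipschitz constants at most $Ce^k$. Choose $g_j\in\Gamma$ whose orbit point is within bounded distance of the point at time $k$ on the ray to $\xi_j$. Put $\mu_k=\sum_j(\int\psi_j\,d\nu)\,\delta_{g_j}$. Then $\|\mu_k\|_{p'}\le Ce^{-Qk/p}$.

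Given $F$, put $f=\sum F(g_j)\psi_j$ and $\tilde f=\sum F(sg_j)\,\psi_j\circ s^{-1}$. Let $E_k$ be the set of edges within a large fixed distance of the $g_j$, so that $|E_k|\le Ce^{Qk}$. Overlapping bump functions correspond to group elements at bounded distance. Hence
$$\int|\tilde f-f|\,d\nu\le Ce^{-Qk}\sum_{E_k}|dF|,\qquad \int\operatorname{Lip}f\,d\nu\le Ce^{(1-Q)k}\sum_{E_k}|dF| .$$

The left side of (0.1) equals $\int(\tilde f-\int f\,d\nu)\,d(s_*\nu)$, and $s_*\nu\le C\nu$. By the Poincaré inequality its modulus is at most $Ce^{(1-Q)k}\sum_{E_k}|dF|$. The Hahn–Banach theorem gives $a_k^s$, supported on $E_k$ and bounded by $Ce^{(1-Q)k}$. Therefore $\|a_k^s\|_{p'}\le Ce^{(1-Q/p)k}$. ∎

The next lemma is where we use that a realization generates its corner.

**Lemma 1.3.** *Let $u$ be a realization, let $f$ be supported in the ball of radius $k\geq 1$ of $\Gamma$, and let $y\in L^p(e\mathcal Me)$, $p\ge2$. Then*
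$$\Big\|\sum_gf(g)\,u_g\big(y-t^{-1}\operatorname{Tr}(y)e\big)u_g^*\Big\|_p\le Ck^C\|f\|_{p'}\|y\|_p .$$

*Proof.* The case $p=\infty$ is trivial. For $p=2$, conjugation permutes the orthogonal basis $(u_\gamma)_{\gamma\ne1}$ of the trace zero elements, up to phases. The stabilizers are cyclic, so this permutation representation is weakly contained in the regular one. The operator in question therefore has norm at most $\|\lambda(|f|)\|$, which is at most $Ck^C\|f\|_2$ by rapid decay ([Jo], [Ha]). Bilinear interpolation gives the other values of $p$. ∎

## 2. Frequency cutoffs on $\Lambda$

An element $x$ has *frequency at most $r$* if $x(h)=0$ for $|h|>r$. For such $x$, rapid decay gives
$$\|x\|_\infty\le C(1+r)^{3/2}\|x\|_2.\tag{2.1}$$
The cocycle and the operator coefficients are harmless, since $x$ is dominated by convolution with $h\mapsto\|x(h)\|_2$. In particular $H^a\subset C_r^*(\Lambda,\omega)\otimes\mathcal K$ for $a>3/2$.

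Fix a smooth even function $0\le\varphi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $T_r$ multiply $x(h)$ by $\varphi(|h|/r)$. We use the following result of Mei and de la Salle [MS, Corollary 2.8 and Theorem 3.1], which rests on a construction of Ozawa [Oz]:

*On a hyperbolic group, the functions $\varphi(|h|/r)$, $r>0$, are Herz–Schur multipliers with uniformly bounded norms.*

Hence the $T_r$ are uniformly completely bounded on $\mathcal M$. By duality and interpolation they are uniformly bounded on every $L^q(\mathcal M)$.

We let $\mathcal M$ act on $L^2(\mathcal M)$ on the left. If $x$ has frequency at most $r$, then
$$\|[T_R,x]\|_{B(L^2)}\le C(r/R)\|x\|_\infty,\tag{2.2}$$
and the same holds for right multiplication. Indeed, let $L$ be multiplication by $|h|$. Then $e^{i\alpha L}xe^{-i\alpha L}$ is a trigonometric polynomial in $\alpha$ of degree at most $r$. Apply Bernstein's inequality and the Fourier integral of $\varphi$.

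Fix $\theta>0$ and put
$$[x]_R=\sup_{r>0}\ \min(1,r/R)^\theta\,\|x-T_rx\|_2 .$$
Since $1-T_r$ kills $T_{r/4}(x)T_{r/4}(y)$, we have
$$[xy]_R\le C\big([x]_R\|y\|_\infty+\|x\|_\infty[y]_R\big).$$
Splitting a product in halves repeatedly, we get for contractions
$$[x_1\cdots x_j]_R\le Cj^C\max_i\,[x_i]_R .\tag{2.3}$$
Since $(1-T_r)T_R=0$ for $r\ge2R$, we also have
$$[T_Rx]_{R'}\le C(R/R')^\theta[x]_R\qquad(R'\ge R).\tag{2.4}$$

Let $X$ be an operator on $L^2(\mathcal M)$ and let $m\ge0$ be affiliated with $\mathcal M$. Write $X\prec m$ if
$$|\langle Xy,z\rangle|^2\le\operatorname{Tr}(myy^*)\operatorname{Tr}(mzz^*)\qquad(y,z\in\mathcal M\cap L^2).$$
By Cauchy–Schwarz, $X_i\prec m_i$ implies $\sum c_iX_i\prec\sum|c_i|m_i$. The next proof is a separation argument of Maurey–Pisier type.

**Lemma 2.1.** *Let $2\le p<\infty$ and $x\in\mathcal M\cap L^2$. Then $[T_R,x]\prec m$ for some $m$ with $\|m\|_p\le C\|x\|_p$. If $x$ has frequency at most $r\le R$, one can take $\|m\|_p\le C(r/R)^{1/p'}\|x\|_p$.*

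*Proof.* Let $X=[T_R,x]$. Hölder's inequality gives
$$|\langle Xy,z\rangle|\le b\,\|y\|_{2p'}\|z\|_{2p'}\le b\,\|yy^*+zz^*\|_{p'}$$
with $b=C\|x\|_p$.

The trilinear form $\langle[T_R,T_r(x)]y,z\rangle$ has norm at most $C$ on $L^1\times L^\infty\times L^\infty$. By (2.2) it has norm at most $Cr/R$ on $L^\infty\times L^2\times L^2$. By interpolation we may take $b=C(r/R)^{1/p'}\|x\|_p$ in the second case.

On the weakly compact convex set $\{m\ge0:\|m\|_p\le b\}$ consider the affine functions
$$m\mapsto\operatorname{Tr}\big(m(yy^*+zz^*)\big)-\operatorname{Re}\langle Xy,z\rangle .$$
Each has a nonnegative maximum. They form a convex cone: to add two of them, use $y_1s_1^*+y_2s_2^*$ and $z_1s_1^*+z_2s_2^*$, where $s_1,s_2\in B(\ell^2)$ are isometries with orthogonal ranges.

By the minimax theorem all these functions are nonnegative at one point $m$. Rescaling $y$ and $z$ gives $X\prec2m$. ∎

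**Lemma 2.2.** *Let $x\in\mathcal M\cap L^2$ be a contraction with $[x]_R\le\varepsilon$, where $R\geq1$. Then $[T_R,x]\prec m+\beta$, with $\|m\|_p\le C\varepsilon^{2/p}$ and a scalar $\beta\ge0$. If $2\theta<p-1$, one can take $\beta=0$. For any $\theta$, one can take $\beta$ tending to $0$ with $\varepsilon R^{3/2}$.*

*Proof.* Lemma 2.1 handles $x-T_Rx$. The part of frequency $0$ commutes with $T_R$. What remains is a finite sum of pieces $x_r=(T_r-T_{r/2})x$, with $r=R,R/2,\dots$ and $r>1/2$. They satisfy $\|x_r\|_\infty\le C$ and $\|x_r\|_2\le C(R/r)^\theta\varepsilon$.

By Lemma 2.1 their commutators have majorants of $L^p$ norm at most $C(r/R)^{(p-1-2\theta)/p}\varepsilon^{2/p}$. These are summable if $2\theta<p-1$.

For any $\theta$, (2.1) and (2.2) bound the operator norm of the sum of their commutators by
$$\beta=C\sum_{j\ge0}2^{-j}\min(1,\,2^{j\theta}\varepsilon R^{3/2}).\qquad ∎$$

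We also need a quantitative form of the Akemann–Ostrand property [AO].

**Lemma 2.3.** *There is a constant $C_1$ with the following property. Let $r\ge1$, let $x_i,y_i\in\mathcal M$ have frequency at most $r$, and let $z\in L^2(\mathcal M)$ satisfy $z(h)=0$ for $|h|<C_1r$. Then*
$$\Big\|\sum x_izy_i\Big\|_2\le C\,\Big\|\sum x_i\otimes y_i^{op}\Big\|_{\min}\|z\|_2 .$$

*Proof.* By almost orthogonality we may assume that $z$ is supported in $\rho\le|h|<2\rho$. We may then pair with a vector $z'$ supported in $\rho/2\le|h|\le3\rho$.

Write $(l,s)$ for the oriented edge from $l$ to $ls$ in the Cayley graph of $\Lambda$. Choose a geodesic $\gamma_h$ from $1$ to each $h$, and let $\alpha_h$ be the indicator of its oriented edges. Put $F_h(l)=\min(1,\max(0,3|l|/|h|-1))$. Let $\beta_h(l,s)=F_h(ls)-F_h(l)$ if $l$ is within distance $D$ of $\gamma_h$, and $0$ otherwise. Here $D$ is a slimness constant for geodesic quadrilaterals. Then $\|\alpha_h\|_2^2=|h|$ and $\|\beta_h\|_2^2\le C/|h|$.

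Let $|a|,|b|\le r$ and $h'=ahb$. If $C_1$ is large, every edge of $a\gamma_h$ along which $F_{h'}$ varies is far from the two short sides of the quadrilateral $1,a,ah,h'$. It therefore starts within $D$ of $\gamma_{h'}$. So the following sum telescopes:
$$\sum_{l,s}\alpha_h(l,s)\beta_{h'}(al,s)=F_{h'}(ah)-F_{h'}(a)=1 .$$

For Hilbert–Schmidt $k$ define
$$J_\alpha(v_h\otimes k)=\sum_{l,s}\alpha_h(l,s)\ v_l\otimes k\otimes v_l^*v_h\otimes\delta_s,$$
and define $J_\beta$ in the same way. The target is a multiple of the coarse $\mathcal M$-bimodule. The telescoping identity gives
$$\Big\langle\sum x_izy_i,z'\Big\rangle=\Big\langle\sum x_i(J_\alpha z)y_i,\,J_\beta z'\Big\rangle .$$
Finally, $\|J_\alpha z\|\le C\rho^{1/2}\|z\|_2$ and $\|J_\beta z'\|\le C\rho^{-1/2}\|z'\|_2$. ∎

## 3. Improving a realization

In this section we may enlarge $\ell^2$ by adding copies of it. Thus finite matrices and columns over $\mathcal M$ are again elements of $\mathcal M$, and $T_r$ acts on them entrywise.

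**Proposition 3.1.** *Assume $(F_p)$, and fix $t>0$ and $0<\theta'<\theta$. There are $R_0\ge A\ge4$ and $\varepsilon_0>0$ with the following property. Let $R\ge R_0$ and $0<\varepsilon\le\varepsilon_0$. Let $u$ be a realization of trace $t$ with $[u_s]_R\le\varepsilon$ for $s\in S$. Assume that $2\theta<p-1$, or that $\varepsilon R^{3/2}\le\varepsilon_0$. Then there is $w$ with $w^*w=u_1$ such that*
$$\|w-u_1\|_2\le A\varepsilon,\qquad [wu_sw^*]_{AR}\le A^{-\theta'}\varepsilon\quad(s\in S).$$

*Proof.* We use a large integer $n$. The constants $C,c$ do not depend on $n,R,\varepsilon,u$. The numbers $R_0$ and $\varepsilon_0$ are chosen after $n$. Thus a term $O_n(\varepsilon^2)$, whose constant depends on $n$, is negligible compared with $e^{-n}\varepsilon$. Write $T=T_R$.

**Step 1. A conjugate that nearly commutes with $T$.** Put $k=n^5$ and $e=u_1$. Define
$$\bar T=\sum_g\mu_k(g)\,u_gTu_g^*,\qquad V_1=\text{the column }\big(\mu_k(g)^{1/2}u_g^*\big)_g,\qquad x_g=V_1u_gV_1^* .$$
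Since $V_1^*V_1=e$, the $x_g$ form a realization. Let $\|y\|_*=\|y\|_2+\varepsilon\|y\|_\infty$. Both $T$ and $\bar T$ are bounded for this norm. We claim that for $|g|\le Ck$,
$$[x_g]_R\le Cn^C\varepsilon,\qquad\|[T,x_g]y\|_2\le Ce^{-ck}\|y\|_* .\tag{3.1}$$
The first bound follows from (2.3), applied to each entry.

For the second, put $X_g=Te-u_gTu_g^*=[T,u_g]u_g^*$. If $[T,u_g]\prec m'$, then $X_g\prec m'+u_gm'u_g^*$. So (2.3) and Lemma 2.2 give one majorant $m+\beta$ for all the $X_s$, $s\in S$, and for
$$X=Te-\bar T=\sum\mu_k(g)X_g .$$
Here $\|m\|_p\le Ck^C\varepsilon^{2/p}$, and $\beta$ is as small as we wish in terms of $n$.

Suppose $\|y\|_*\le C\varepsilon$. Then $\|yy^*\|_{p'}\le C\varepsilon^{2/p'}$, and hence
$$\operatorname{Tr}\big((m+\beta)yy^*\big)\le Ck^C\varepsilon^2 .\tag{3.2}$$
Let $f$ be $\mu_k$ or one of the functions $|a_k^s(\cdot,s')|$, and apply Lemma 1.3 to $eme$. The scalar terms have size at most $C\|f\|_1(k^C\varepsilon^{2/p}+\beta)$, which is at most $e^{-k}$ once $\varepsilon_0$ is small. We get
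$$\sum_gf(g)\operatorname{Tr}\big((m+\beta)u_g^*yy^*u_g\big)\le Ce^{-ck}\varepsilon^2 .\tag{3.3}$$

Let $z=(u_s\bar Tu_s^*-\bar T)y$, so that $\|z\|_*\le C\varepsilon$. By (0.1), Cauchy–Schwarz and (3.3),
$$\|z\|_2^2=-\sum_{g,s'} a_k^s(g,s')\langle X_{s'}u_g^*y,u_g^*z\rangle\le Ce^{-ck}\varepsilon^2 .$$
By homogeneity and the Leibniz rule, $\|[\bar T,u_g]y\|_2\le Ce^{-ck}\|y\|_*$ for $|g|\le Ck$.

Next let $z_g=Xu_g^*y$. Use (3.3) for $y$ and (3.2) for each $z_g$:
$$\sum\mu_k(g)\|z_g\|_2^2=\sum\mu_k(g)\langle Xu_g^*y,z_g\rangle\le Ce^{-ck}\varepsilon^2 .$$
The entries of $(TV_1-V_1\bar T)y$ are $\mu_k(g)^{1/2}(z_g+[\bar T,u_g^*]y)$. Therefore
$$\|(TV_1-V_1\bar T)y\|_2\le Ce^{-ck}\|y\|_* .$$

The adjoint operator is also bounded for $\|\cdot\|_*$. For $z=(V_1^*T-\bar TV_1^*)y$ we have $\|z\|_2^2=\langle y,(TV_1-V_1\bar T)z\rangle$, so the adjoint obeys the same estimate with a smaller $c$. Now (3.1) follows from
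$$[T,x_g]=(TV_1-V_1\bar T)u_gV_1^*+V_1[\bar T,u_g]V_1^*+V_1u_g(\bar TV_1^*-V_1^*T).$$

**Step 2. The cocycle identity.** From now on $e=x_1$ and $\mu=\mu_n$. Let $G$ be the set of unimodular multiples of the $x_g$ with $|g|\le C_2n$. The constant $C_2$ is large enough to cover all group elements used below. Put
$$K=e^{n^4},\qquad x^\sharp=x-Tx,\qquad x^\flat=T_{R/K}x .$$
Write $y\approx z\ (\delta)$ when $\|y-z\|_2\le Cn^C\delta\varepsilon$.

Call $y$ *small* if $\|y\|_\infty\le C$ and $\|y\|_2\le Cn^CK^\theta\varepsilon$. For $x\in G$ and $r\ge R/K$, the element $x-T_rx$ is small. Hence a product of boundedly many truncations $T_{r_i}(y_i)$, with $y_i\in G$ and $r_i\geq R/K$, differs from the product of the $y_i$ by a small element.

Let $x\in G$. Since $k=n^5$, (3.1) gives
$$(xy)^\sharp\approx xy^\sharp\quad(1/K)\qquad\text{for small }y.$$
On the other hand,
$$(xy)^\sharp\approx x^\sharp y\quad(r/R)\qquad\text{if }\|y\|_\infty\le C\text{ and }y\text{ has frequency at most }r\le R/2 .$$
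Indeed, $T_{R/4}x$ contributes nothing to either side, and we apply (2.2) to the vector $x-T_{R/4}x$.

Writing $y=y^\flat+(y-y^\flat)$, we obtain
$$(xy)^\sharp\approx x^\sharp y^\flat+xy^\sharp\quad(1/K)\qquad(x,y\in G).\tag{3.4}$$

Let $\mathcal B$ consist of the linear combinations of elements $x^\sharp$ and $x^\sharp y^\flat$ $(x,y\in G)$ whose coefficients have total modulus at most $2$. Each $b\in\mathcal B$ has $\|b\|_\infty\le C$ and $\|b\|_2\le Cn^C\varepsilon$. Comparing the two formulas for $(xy)^\sharp$ gives
$$by\approx0\quad(r/R)\qquad\text{for }b\in\mathcal B\text{ and small }y\text{ of frequency at most }r\in[R/K,R/4].\tag{3.5}$$
Thus, to the right of an element of $\mathcal B$, truncations multiply like group elements. For example, $bx^\flat y^\flat\approx b(xy)^\flat\ (1/K)$.

Finally, $x^\sharp$ is orthogonal to all frequencies at most $R$. So $\operatorname{Tr}(be^\flat)=0$, and
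$$\operatorname{Tr}(be)=\operatorname{Tr}\big(b(e-e^\flat)\big)=O_n(\varepsilon^2)\qquad(b\in\mathcal B).\tag{3.6}$$

**Step 3. Averages.** We claim that if $b\in\mathcal B$, and $f$ is $\mu$ or one of the $a_n^s(\cdot,s')$, then the three sums
$$\sum f(g)\,x_gb\,x_g^{\flat*},\qquad\sum |f(g)|\,x_gbb^*x_g^*,\qquad\sum |f(g)|\,x_g^\flat b^*b\,x_g^{\flat*}\tag{3.7}$$
are all $\approx0\ (e^{-cn})$. Recall that $\|f\|_2\le Ce^{-cn}$ and $\|f\|_1\le e^{Cn}$.

Let $\gamma=e^{-n^3}$. Split $b=b_0+b_1$, where $b_0=1_{[0,\gamma]}(|b^*|)\,b$. Then $\|b_0\|_\infty\le\gamma$ and $\|b_1\|_1=O_n(\varepsilon^2)$. Also $|b_1|=jb$ for a partial isometry $j$ with $\|j\|_2\le\|b\|_2/\gamma$. Lemma 1.3 gives
$$\sum|f(g)|\,x_g|b_1^*|x_g^*\approx0\quad(e^{-cn}).\tag{3.8}$$

Let $T'=T_{C_1R/K}$. By (3.5),
$$\|T'(|b_1|)\|_2^2=\operatorname{Tr}\big(j\,b\,T'^2(|b_1|)\big)\le Cn^C\varepsilon^2/(\gamma K).$$
So $T'(|b_1|)$ is negligible, even after multiplication by $\|f\|_1$.

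Lemma 2.3 applies to $(1-T')(|b_1|)$. The unitaries $x_g\otimes(x_g^*)^{op}$ form a representation of $\Gamma$ with the regular character. By complete boundedness of $T_{R/K}$, the tensor norm in that lemma is at most $C\|\lambda(|f|)\|\le Cn^Ce^{-cn}$. Thus
$$\sum|f(g)|\,x_g^\flat|b_1|x_g^{\flat*}\approx0\quad(e^{-cn}).\tag{3.9}$$

We have $b^*b=b_0^*b_0+|b_1|^2$, with $\|b_0^*b_0\|_2\le\gamma\|b\|_2$ and $|b_1|^2\le C|b_1|$, and similarly for $bb^*$. So (3.8) and (3.9) settle the last two sums in (3.7).

For the first sum, write $b_1=|b_1^*|^{1/2}j^*|b_1|^{1/2}$. Then $\sum f(g)x_gb_1x_g^{\flat*}$ is a row times a column. By Hölder's inequality in $L^4$, its $L^2$ norm is at most the geometric mean of the $L^2$ norms of (3.8) and (3.9).

It remains to treat $b_0$, which also satisfies (3.5). Let $K_1=e^{n^2}$. Then
$$b_0x_g^{\flat*}\approx b_0T_{R/K_1}(x_g^*)\quad(1/K_1),\qquad b_0T_{R/K_1}(x_g^*)\approx b_0x_g^*\quad(\gamma K_1^\theta).$$
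Both errors remain negligible after multiplication by $\|f\|_1$. Lemma 1.3 now bounds $\sum f(g)x_gb_0x_g^*$, because $\operatorname{Tr}(b_0e)=O_n(\varepsilon^2)$ by (3.6). This proves the claim.

**Step 4. Solving the cocycle equation.** Put $B(g)=x_g^\sharp x_g^{\flat*}$. This does not change when $x_g$ is multiplied by a phase. By (3.4) and (3.5),
$$B(gg')\approx B(g)+x_gB(g')x_g^{\flat*}\quad(1/K).$$

Let $\zeta=\sum\mu(g)B(g)\in\mathcal B$. Apply (0.1) to $B$ and use Step 3:
$$B(s)+x_s\zeta x_s^{\flat*}-\zeta\approx\sum_{g,s'} a_n^s(g,s')\,x_gB(s')x_g^{\flat*}\approx0\quad(e^{-cn}).$$
Telescoping along a word and using (3.5), we find
$$B(g)\approx\zeta-x_g\zeta x_g^{\flat*}\quad(e^{-cn})$$
for words of length $O(n)$.

Multiply on the right by $x_g^\flat$. By (3.5) and (3.4), the left side becomes $x_g^\sharp e^\flat\approx x_g^\sharp-x_ge^\sharp$. Also $\zeta x_g^{\flat*}x_g^\flat\approx\zeta$ by (3.5). With $\zeta'=\zeta-e^\sharp\in\mathcal B$, we obtain
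$$x_g^\sharp\approx\zeta x_g^\flat-x_g\zeta'\quad(e^{-cn}).\tag{3.10}$$

**Step 5. Removing the coboundary.** Consider the three columns
$$V=\big(\mu(g)^{1/2}x_g^*\big)_g,\qquad P=\big(\mu(g)^{1/2}\zeta x_g^{\flat*}\big)_g,\qquad Z=\big(\mu(g)^{1/2}\zeta'^*x_g^*\big)_g .$$
Step 3 shows that $P^*P$, $Z^*Z$ and $V^*P$ are $\approx0\ (e^{-cn})$. So is $V^*Z$, by Lemma 1.3 and (3.6). In particular,
$$\|P\|_4^2+\|Z\|_4^2\le Cn^Ce^{-cn}\varepsilon .$$

Let $K_2=e^{\sqrt n}$. In the rest of this step all approximations have error $(1/K_2)$. For $s\in S\cup\{1\}$ put $y_s=Vx_sV^*$. Apply (3.10) to the entries $x_g^*x_sx_{g'}$ of $y_s$, and then apply (3.5). This gives
$$y_s^\sharp\approx P\,T_{R/K_2}(x_sV^*)-Vx_sZ^* .$$
Since $\|(1-T_{R/K_2})(x_sV^*)\|_4^2\le Cn^CK_2^\theta\varepsilon$, Hölder's inequality lets us drop the truncation:
$$y_s^\sharp\approx Px_sV^*-Vx_sZ^* .$$

For $s=1$ the left side is selfadjoint. Compare the right side with its adjoint and multiply by $V$ on the right. This gives $Pe\approx-Z$. Hence
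$$Ty_s\approx y_s+Zx_sV^*+Vx_sZ^*\approx y_s+[Y,y_s],\qquad\text{where }Y=ZV^*-VZ^* .$$
The element $Y$ is skew-adjoint. The second order Taylor remainder of $\exp(Y)y_s\exp(-Y)$ has $L^2$ norm at most $2\|Y\|_4^2$.

Put $v=\exp(Y)VV_1$. Then $v^*v=u_1$, and we have proved that
$$vu_sv^*\approx Ty_s\quad(1/K_2).$$
Set $A=K_2^{1/\theta}$. Since $[y_s]_R\le Cn^C\varepsilon$, (2.4) gives $[vu_sv^*]_{AR}\le Cn^CA^{-\theta}\varepsilon$.

**Step 6. Returning near the identity.** Since $\|Y\|_2\le Cn^C\varepsilon$, we have $[v]_R\le Cn^C\varepsilon$. Place the range of $v$ in a new copy of $\ell^2$, so that $vv^*\perp u_1$. Then $J=v^*-v$ satisfies $\exp(\frac\pi2J)\,v=u_1$.

Let $U=\exp(\frac\pi2T(J))$ and $w=Uv$. The element $U$ is unitary, and
$$\|w-u_1\|_2\le\tfrac\pi2\|J-T(J)\|_2\le Cn^C\varepsilon .$$
By (2.3), (2.4) and the exponential series, $[U]_{AR}\le Cn^CA^{-\theta}\varepsilon$. Therefore $[wu_sw^*]_{AR}\le Cn^CA^{-\theta}\varepsilon$.

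Since $A=e^{\sqrt n/\theta}$ grows faster than any power of $n$, both conclusions hold for large $n$. ∎

## 4. Proof of the regularity theorem

*Proof of Theorem A.* (i) Choose $p$ such that $(F_p)$ holds, and positive numbers $\theta',\theta$, with $a<\theta'<\theta<(p-1)/2$. By square summability, $[u_s]_R\to0$ as $R\to\infty$. So we may start applying Proposition 3.1 at some $R,\varepsilon$, and repeat indefinitely.

We obtain realizations $u^{(j)}$ and partial isometries $w_j$, at the parameters $R_j=A^jR$ and $\varepsilon_j=A^{-j\theta'}\varepsilon$. Only countably many copies of $\ell^2$ are added.

The products $w_j\cdots w_0$ converge in $L^2$ to a partial isometry $w$ with $w^*w=u_1$, and $\|wu_sw^*-u_s^{(j)}\|_2\le C\varepsilon_j$. Hence
$$\|(1-T_{R_j})(wu_sw^*)\|_2\le CR_j^{-\theta'} .$$
By (2.3), with exponent $\theta'$, the same decay holds for each $wu_gw^*$. So these elements lie in $H^a$.

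(ii) By (i) we may assume that $u$ lies in $H^a$ for some $a>3/2$. For $\theta\ge a$ we then have $R^{3/2}[u_s]_R\to0$. So the second alternative of Proposition 3.1 applies.

If $\theta'>3/2$, the quantity $\varepsilon_jR_j^{3/2}$ tends to zero along the iteration. Moreover $[x]_R$ decreases when $\theta$ increases. After finitely many steps we may therefore replace $(\theta',\theta)$ by $(\theta'+1,\theta+1)$, and we do so infinitely often.

Then $\varepsilon_j$ decays faster than every power of $R_j$, and $R_{j+1}\le R_j^2$. Also $\|w_j-u_1^{(j)}\|_2\le R_j\varepsilon_j$, and these bounds decrease geometrically. The limit realization lies in $H^\infty$. ∎

## 5. The conformal dimension

Give $\Lambda$ its right invariant word metric, so that it acts on $\partial\Lambda$ on the right. The group $\Lambda$ is non-elementary, because $\mathcal N$ is not amenable. For $y\in\Lambda$ choose $\xi(y)\in\partial\Lambda$ such that a ray from $1$ to $\xi(y)$ passes within bounded distance of $y$.

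Let $f\in C(\partial\Lambda)$ act on $\mathcal H=\ell^2(\Lambda)\otimes\ell^2$ as multiplication by $f\circ\xi$. The next lemma is a Hankel operator estimate of the kind used in quantized calculus [Co, Chapter IV].

**Lemma 5.1.** *Let $d$ be an Ahlfors $Q$-regular metric on $\partial\Lambda$, quasisymmetric to a visual metric. Let $p>\max(2,Q)$. If $f$ is $d$-Lipschitz and $x\in\mathcal M\cap H^{1/2}$, then $[f,x]$ belongs to the Schatten class $S_p(\mathcal H)$.*

*Proof.* Take a Whitney partition of the complement of the diagonal in $\partial\Lambda\times\partial\Lambda$ into rectangles $U\times U'$. At level $j$ the sides have visual diameter at most $C2^{-j}$, and their distance is comparable to $2^{-j}$. The sides at one level belong to one partition of $\partial\Lambda$ into dyadic cubes, and each occurs in boundedly many rectangles.

Suppose $\xi(hy)\in U$ and $\xi(y)\in U'$. Then the geodesic $[y,hy]$ passes within bounded distance of the initial segment of length $C(j+1)$ of a fixed ray to $U$. This geodesic is a translate of $[1,h]$, so there are at most $C(j+1)(1+|h|)$ such $y$. Hence
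$$\|1_Ux1_{U'}\|_{S_2}\le C(j+1)^{1/2}\|x\|_{H^{1/2}} .$$

The part of $[f,x]$ at level $j$ therefore has $S_p$ norm at most
$$C(j+1)^{1/2}\Big(\sum\operatorname{diam}_d(U\cup U')^p\Big)^{1/p}\|x\|_{H^{1/2}} .$$
By quasisymmetry and regularity, $\sum\operatorname{diam}_d(U\cup U')^Q$ is bounded, and the largest of these diameters decays exponentially in $j$. So the series over $j$ converges. ∎

*Proof of Theorem B.* Suppose the conformal dimension is smaller than $p(\Gamma)$. Choose $d$ and $p$ as in Lemma 5.1 such that $(F_p)$ holds. By Theorem A we may assume that $u$ lies in $H^{1/2}$.

The vectors $\eta\in e\mathcal H$ for which $(u_g^*\eta)_g$ is a Bessel family are dense, since $e\mathcal H$ is a normal module over $\mathcal L(\Gamma,\sigma)$. For such $\eta$ and Lipschitz $f$, put $F(g)=\langle fu_g^*\eta,u_g^*\eta\rangle$. The increments $F(gs)-F(g)$ are diagonal coefficients of $[u_s,f]u_s^*\in S_p$ along a Bessel family. They therefore belong to $\ell^p(\Gamma)$.

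By (0.1) and Hölder's inequality, $\sum\mu_k(g)(F(sg)-F(g))\to0$. Hence a point-weak cluster point $\Phi$ of the maps
$$f\mapsto\sum\mu_k(g)\,u_gfu_g^*$$
is a unital positive map from $C(\partial\Lambda)$ to the commutant of $u(\Gamma)$ on $e\mathcal H$. This commutant is the finite algebra generated by the right action of $\Lambda$.

The map $f\mapsto f\circ\xi$ is $\Lambda$-equivariant modulo $c_0(\Lambda)$. Functions in $c_0(\Lambda)$ compress to compact operators on $e\mathcal H$, because $\operatorname{Tr}e<\infty$. The averages of a compact operator tend weakly to $0$, because $\|\mu_k\|_\infty\to0$. So $\Phi$ is equivariant. Composing it with the trace gives an invariant probability measure on $\partial\Lambda$, which is impossible.

For the last assertion, Lemma 1.2 and the first assertion give $Q'\ge Q>2$. Now exchange the two groups. ∎

## 6. Reduced $C^*$-algebras and the quantization of the ball

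*Proof of Theorem C.* By Theorem A(ii) assume that $u$ lies in $H^\infty$. Let $\mathfrak A=C^*(u_g:g\in\Gamma)$ and $\mathfrak B=C_r^*(\Lambda,\omega)\otimes\mathcal K$. Then $\mathfrak A\subset e\mathfrak Be$, and we prove equality.

Let $W_0y=\sum\mu_k(g)u_gyu_g^*$, acting on $eL^2(\mathcal M)$. By Lemma 1.3, for large $k$ it is close in norm to the projection onto $\mathbb Ce$. Approximate the $u_g$ in norm by contractions $b_g\in M_m(\mathcal N)$ of finite frequency, and put
$$Wy=\sum\mu_k(g)u_gyb_g^* .$$
If the approximations are good enough, $W$ has a simple eigenvalue $\lambda$ with $|\lambda|\ge1/2$. Moreover $\lambda^{-j}W^j$ converges at the rate $O(8^{-j})$ to an idempotent of rank one. Let $\xi$ span its range. Note that $\xi=\xi1_m$, where $1_m$ is the unit of $M_m(\mathcal N)$.

Choose $y\in eH^\infty$ with $\lambda^{-j}W^jy\to\xi$. By (2.3) with $\theta=4$,
$$\|(1-T_r)\xi\|_2\le C2^jj^Cr^{-4}+C8^{-j}.$$
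Taking $2^j$ comparable to $r$ and using (2.1), we get $\xi\in\mathfrak B$.

Now identify $\mathcal M$ with $e\mathcal Me\,\overline\otimes\,B(\ell^2)$, and apply Theorem A(ii) with the groups exchanged. Taking $m$ orthogonal copies of the resulting partial isometry, we get $v$ with $v^*v=1_m$ such that $vbv^*$ is rapidly decreasing over $\Gamma$ whenever $b\in M_m(\mathcal N)$ has finite frequency.

We have $(Wy)v^*=\sum\mu_k(g)\,u_g(yv^*)(vb_gv^*)^*$. So the same argument, with the cutoffs of $\Gamma$, gives $\xi v^*\in\mathfrak A\otimes\mathcal K$. For $b\in\mathfrak B$ it follows that
$$\xi b\xi^*=(\xi v^*)(vbv^*)(\xi v^*)^*\in\mathfrak A .$$

By Lemma 1.3 and rapid decay, the averages $\sum\mu_l(g)u_gzu_g^*$ converge in norm to $t^{-1}\operatorname{Tr}(z)e$ for polynomials $z$, hence for all $z\in\mathfrak A$. This is Powers' averaging property. So for large $l$ the element $d=\sum\mu_l(g)u_g\xi\xi^*u_g^*$ is invertible in $\mathfrak A$. For $b\in e\mathfrak Be$,
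$$dbd=\sum_{g,g'}\mu_l(g)\mu_l(g')\,u_g\,\xi\,(\xi^*u_g^*bu_{g'}\xi)\,\xi^*u_{g'}^*\in\mathfrak A .$$
Thus $\mathfrak A=e\mathfrak Be$. The same averaging for $\Lambda$ shows that $\mathfrak B$ is simple. So the corner is full, and the two reduced algebras are Morita equivalent.

Suppose now that the cocycles are trivial. The Baum–Connes conjecture holds for hyperbolic groups ([La], [MY]). For torsion-free ones it identifies the $K$-theory of the reduced algebra with the $K$-homology of the classifying space, and it shows that traces of projections are integers. Hence $t$ and $1/t$ are integers, and $K_*(B\Gamma)\cong K_*(B\Lambda)$. The Euler characteristic is the difference of the ranks of $K_0$ and $K_1$. ∎

*Proof of Corollary D.* The multiplier of $\pi_r$ on $\Gamma$ is $\sigma_r=\exp(ir\kappa)$. The real cocycle $\kappa$ comes from the logarithms of the Jacobians. It represents a nonzero multiple of the Kähler class of the compact quotient.

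As in [Ra, Proposition 3.5], a fundamental domain identifies the weighted $L^2$ space of the ball with a multiple of the $\sigma_r$-regular representation. So $\mathcal A_r$ is stably isomorphic to the opposite algebra of $\mathcal L(\Gamma,\sigma_r)$. Also $p(\Gamma)\ge2n>4$.

Suppose that uncountably many $\mathcal A_r$ are stably isomorphic to $\mathcal A_{r_0}$. By Theorem A(ii), each corresponding pair $(\Gamma,\sigma_r)$ has a realization in the separable algebra $C_r^*(\Gamma,\sigma_{r_0})\otimes\mathcal K$. Hence there are $r\ne r'$, arbitrarily close, whose realizations $u,u'$ are arbitrarily close in norm on a given finite set. After a small conjugation they have the same unit $e$.

Since $[\kappa]\ne0$, there are a relation $\prod[g_i,h_i]=1$ in $\Gamma$ and a real number $\alpha\ne0$ such that
$$\prod[u_{g_i},u_{h_i}]=\exp(ir\alpha)\,e,\qquad\prod[u'_{g_i},u'_{h_i}]=\exp(ir'\alpha)\,e .$$

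We conclude with the determinant argument of [HS]. Join the two tuples by short smooth paths of unitaries, and let $D(s)$ be the product of commutators along the paths. Then $\operatorname{Tr}(D^{-1}D')=0$, and $D(s)$ stays close to $\exp(ir\alpha)e$. So $\operatorname{Tr}\log(\exp(-ir\alpha)D(s))$ is constant. This gives $(r'-r)\alpha=0$, a contradiction. ∎
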